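\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\bG}{\mathbf G}\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}\newcommand{\fr}{\mathfrak r}\newcommand{\fm}{\mathfrak m}
\newcommand{\SL}{\operatorname{SL}}\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}\newcommand{\vol}{\operatorname{vol}}
\newcommand{\df}{\operatorname{def}}\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\ix}[1]{\langle #1\rangle}

\title{Polynomial Effectivity of Ratner's Theorem on $p$-adic Homogeneous Spaces}
\author{Claude}
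\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove Ratner's equidistribution theorem with a polynomial error term for arbitrary one-parameter unipotent flows on exponentially mixing arithmetic quotients of semisimple $p$-adic groups. Any centralizer and any intermediate subgroups are allowed, and the estimates are uniform over congruence covers. It follows that orbits of algebraic points equidistribute at a polynomial rate unless they are confined to a compact orbit of a proper subgroup. In the absence of such orbits, almost maximal entropy along a single unipotent direction forces an invariant measure to be close to Haar measure.
\end{abstract}

\section{Statement of the Result}

Let $\bG<\SL_m$ be a connected semisimple $\Q$-group with $\bG(\R)$ compact, and let $G$ be an open subgroup of $\bG(\Q_p)$. Then $\Gamma_0=G\cap\SL_m(\Z[1/p])$ is a cocompact lattice in $G$. Groups over finite extensions of $\Q_p$ are included by restriction of scalars. For $\Gamma<\Gamma_0$ of finite index put $X=\Gamma\backslash G$, with Haar probability measure $m_X$.

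Fix a non-trivial $\Q_p$-homomorphism $\varphi:\SL_2\to\bG$ with $H=\varphi(\SL_2(\Q_p))\subset G$, and write
\[
u(t)=\varphi\begin{pmatrix}1&t\\0&1\end{pmatrix}=\exp(t\mathsf e),\qquad
u^-(t)=\varphi\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad
a=\varphi\begin{pmatrix}p&0\\0&p^{-1}\end{pmatrix}.
\]
By the Jacobson--Morozov theorem, every one-parameter unipotent subgroup $U$ of $\bG(\Q_p)$ has the form $\{u(t)\}$. After conjugating by $\operatorname{GL}_m(\Z[1/p])$ we may assume that $K_H=\varphi(\SL_2(\Z_p))$ lies in $\SL_m(\Z_p)$. Let $K(l)=\{g\in G:g\equiv1\bmod p^l\}$. A real function on $X$ has \emph{level} $l$ if it is $K(l)$-invariant.

As in R\"uhr's paper \cite{Ru}, we assume exponential mixing: there are $c,\alpha,\theta>0$ such that
\begin{equation}\label{mix}
|\langle f_1(\cdot\,a^n),f_2\rangle|\le c\,p^{\alpha l-\theta n}\|f_1\|_2\|f_2\|_2\qquad(n\ge0)
\end{equation}
for all $f_1,f_2$ of level $l$ and integral zero. For example, let $\bG$ be simply connected, $G=\bG(\Q_p)$, and suppose that $H$ lies in no proper normal $\Q$-subgroup. Then \eqref{mix} holds for all congruence subgroups $\Gamma$ with the same constants \cite{Cl,GMO}.

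Call $L<G$ \emph{proper} if it is the intersection of $G$ with an algebraic subgroup of dimension less than $\dim\bG$. Let $\vol(xL)$ be the number of orbits of $L\cap K(1)$ in $xL$. An orbit of finite volume is compact.

\begin{theo}\label{main}
There is $A=A(G,\varphi,c,\alpha,\theta)$ with the following property. Let $\Gamma$ satisfy \eqref{mix}, let $l\ge1$ be an integer with $p^l\ge[\Gamma_0:\Gamma]$, let $x\in X$, and let $T\ge p^{Al}$ be a power of $p$. Then at least one of the following holds.
\begin{enumerate}
\item For every $f$ of level $l$,
\[
\Big|\frac1T\int_{|t|\le T}f(xu(t))\,dt-\int f\,dm_X\Big|\le p^{-l}\|f\|_\infty .
\]
\item There is a proper subgroup $L$ such that for all $|t|\le T$ the group $L_t=u(-t)Lu(t)$ satisfies
\[
\vol(xu(t)L_t)\le p^{Al}\qquad\text{and}\qquad \operatorname{dist}(\mathsf e,\Lie L_t)\le p^{Al}/T .
\]
\end{enumerate}
\end{theo}

In the second case the trajectory is carried by a moving compact orbit of small volume, to which it is almost tangent. For expanding translates the obstruction is a single orbit.

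\begin{theo}\label{translates}
With $A,\Gamma,l,x$ as above and $n\ge Al$, at least one of the following holds.
\begin{enumerate}
\item $\big|\int_{\Z_p}f(xu(t)a^n)\,dt-\int f\,dm_X\big|\le p^{-l}\|f\|_\infty$ for every $f$ of level $l$.
\item There are $g_1\in G$ with $\|g_1-1\|\le p^{Al-n}$ and a proper subgroup $L\supset H$ with $\vol(xg_1L)\le p^{Al}$.
\end{enumerate}
\end{theo}

\begin{cor}\label{algebraic}
Suppose that $\varphi$ is defined over a number field and that $x=\Gamma g$, where $g$ has algebraic entries. If $xL$ is non-compact for every proper $L\supset H$, then there is $\kappa>0$ such that for all $n\geq0$ and all $f$ of level $l$
\[
\Big|\int_{\Z_p}f(xu(t)a^n)\,dt-\int f\,dm_X\Big|\ll p^{\,l-\kappa n}\|f\|_\infty .
\]
\end{cor}

For $n\in\Z$ let $\mathcal A_n$ be the $\sigma$-algebra of $u(p^{-2n}\Z_p)$-invariant Borel sets. The entropy contribution of $U$ for an $a$-invariant probability measure $\mu$ is $h_\mu(a,U)=H_\mu(\mathcal A_0\mid\mathcal A_1)\le2\log p$.

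\begin{cor}\label{entropy}
Suppose that no proper $L\supset H$ has a compact orbit in $X$. Then every $a$-invariant probability measure $\mu$ and every $f$ of level $l\geq1$ satisfy
\[
\Big|\int f\,d\mu-\int f\,dm_X\Big|\ll_X \sqrt l\,\|f\|_\infty\,\big(2\log p-h_\mu(a,U)\big)^{1/2}.
\]
\end{cor}

R\"uhr \cite{Ru} proved a square-root bound in terms of the deficit of the total entropy. His key input is effective equidistribution of the full horospherical group, which follows from mixing. Theorem \ref{translates} supplies this input for a single unipotent direction.

Without a rate, the $p$-adic theory is due to Ratner \cite{Ra} and Margulis--Tomanov \cite{MT}. Over $\R$, polynomial rates are known for closed semisimple orbits \cite{EMV}, for unipotent flows in quasi-split groups of absolute rank two \cite{LMW,Ya,LMWY}, and for certain unipotent subgroups of a group $H$ for which $\Lie G/\Lie H$ is irreducible \cite{Li25}. Over $\Q_p$, Lin \cite{Li24} proved polynomial density in $\SL_2\times\SL_2$. The closest result is that of Lindenstrauss, Mohammadi and Yang \cite{LMY}, who sketch a proof of polynomial equidistribution for $S$-arithmetic quotients of forms of $\SL_2^k$. To our knowledge, no theorem of this kind was known for a general semisimple $p$-adic group.

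The exponent $A$ comes from a compactness argument, and we obtain no numerical value for it. We do not treat non-arithmetic lattices or positive characteristic.

\section{Outline of the Proof}

Suppose that equidistribution fails. By the spectral gap, a set of times of subpolynomial density is then sent into a set of less than full dimension. This is the last step of \cite{Ve,LMW} read backwards. The works cited above go on to raise the dimension by projection theorems. We use no projection theorem and no sum-product estimate. We pass to an ultraproduct, where Hrushovski's coarse dimension \cite{Hr} plays the role of entropy, and run a measure classification argument at all polynomial scales at once.

Submodularity of entropy shows that the deficiency of dimension transverse to $H$ cannot increase with time (Section \ref{sec:convex}). Submodularity is used for a related purpose in \cite{BH,Li25}. We then choose a point of \emph{maximal} deficiency. Maximality has two consequences: the point has full dimension along $H$, and it is ergodic for $U$ in a suitable sense.

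In Section \ref{sec:bowen} we adapt Ratner's shearing argument, in the form given in \cite{Ei} for $\SL_2$-invariant measures. It yields a proper subalgebra $\fl\supset\Lie H$ such that the dimension transverse to the normalizer of $\fl$ is bounded.

Recurrence then produces a rational vector that is almost fixed by $H$, as in the closing lemmas of \cite{EMV,LMMSW}. This is excluded by a first-entrance argument in the spirit of \cite{DM,LMMS}.

\section{Rational Vectors and Avoidance}\label{sec:vectors}

Implied constants depend only on $G,\varphi,c,\alpha,\theta$. Let $\rho$ be the conjugation representation on $\Mat_m$. Let $\bG$ act on $\mathsf V=\bigoplus_i\bigwedge^i\operatorname{End}(\Mat_m)$ through left multiplication by $\rho$. The maximum norm on $\mathsf V(\Q_p)$ is $\SL_m(\Z_p)$-invariant. Put
\[
\cV=\{\rho(\gamma_1)\wedge\dots\wedge\rho(\gamma_i):\gamma_1,\dots,\gamma_i\in\Gamma_0\}\setminus\mathsf V^{\bG}.
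\]
This set is $\Gamma_0$-invariant. Its elements have coordinates in $\Z[1/p]$ and are bounded in $\mathsf V(\R)$. As $\Gamma_0$ is cocompact, uniformly in $g\in G$ and $R\ge1$ we have
\begin{equation}\label{count}
\|g^{-1}v\|\gg1\quad(v\in\cV),\qquad \#\{v\in\cV:\|g^{-1}v\|\le R\}\ll R^{\dim\mathsf V}.
\end{equation}
All our results follow from the next statement.

\begin{prop}\label{key}
There is $A_1$ such that the following holds for $\Gamma,l$ as in Theorem \ref{main} and $n\ge A_1l$. If (1) of Theorem \ref{translates} fails for $x=\Gamma g$, then some $v\in\cV$ satisfies $\|(gu(t)a^n)^{-1}v\|\le p^{A_1l}$ for all $t\in\Z_p$.
\end{prop}

On a vector of weight $\mu$, the element $a$ acts by $p^\mu$. Fix an integer $q\ge2|\mu|$ for all weights $\mu$ of $\Mat_m$ and $\mathsf V$. Write $w=w^0+w^1$, with $w^0$ fixed by $H$ and $w^1$ in the invariant complement. We use two standard facts.
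\begin{itemize}
\item (Remez.) A non-zero polynomial $P$ of degree at most $q$ satisfies $|P|\le\epsilon\sup_{\Z_p}|P|$ only on a subset of $\Z_p$ of measure $\ll\epsilon^{1/q}$.
\item In an irreducible $H$-module, the highest weight coordinate of $u(t)w$ is a polynomial in $t$ whose supremum on $\Z_p$ is $\gg\|w\|$.
\end{itemize}

\begin{lemma}\label{avoid}
Put $v(i,t)=(gu(t)a^i)^{-1}v$. Let $i_0\ge0$, $R\ge1$ and $0<\epsilon\le1$. Suppose that $\sup_{t\in\Z_p}\|v(i_0,t)\|$ exceeds a sufficiently large constant times $R$ for every $v\in\cV$. Then the set of $t\in\Z_p$ for which some $v\in\cV$ has $\|v(i_0,t)\|\le R$ and $\|v(i_0,t)^1\|\le\epsilon$ has measure $\ll R^{\dim\mathsf V}\epsilon^{1/q}$.
\end{lemma}
\begin{proof}
Given such $t$ and $v$, let $i\ge0$ be minimal with $\|v(i,t)^1\|\le1$. The component $v(i,t)^0$ does not depend on $i$ or $t$, so $\|v(i,t)\|\ll R$. Fix $i$ and $t_0=t\bmod p^{2i}$. By \eqref{count} there are $O(R^{\dim\mathsf V})$ possible $v$. For $t=t_0+p^{2i}t'$ we have $v(i_0,t)=a^{i-i_0}u(-t')v(i,t_0)$.

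If $i>0$, minimality gives $\|v(i,t_0)^1\|\gg1$, so $\sup_{t'}\|v(i_0,t)^1\|\gg p^{i_0-i}$. By Remez, the relevant $t'$ have measure $\ll(\epsilon p^{i-i_0})^{1/q}$. If $i=0$, the hypothesis shows that the supremum is at least $1$, and the measure is $\ll\epsilon^{1/q}$. Now sum over $i$.
\end{proof}

\section{Notation and Facts about Coarse Dimension}\label{sec:coarse}

From here to the end of Section \ref{sec:closing} we assume that Proposition \ref{key} is false. For each $k\geq1$ choose a counterexample $(\Gamma,l,n,x,f)$ with $A_1=k\cdot k!$, and put $N=l\cdot k!$. After an affine change of $f$ we have
\begin{equation}\label{bad}
|f|\le1,\qquad\int f\,dm_X=0,\qquad\int_{\Z_p}f(xu(t)a^n)\,dt\ge2\eta,\qquad\eta=p^{-l}/4 .
\end{equation}
We work in an ultrapower, along a non-principal ultrafilter on the indices $k$, of a set-theoretic universe containing all these objects. We keep the same letters for the ultralimits and omit stars. Thus $l=o(N)$, the ratio $n/N$ is infinite, and $N$ is divisible by every standard positive integer. The letters $j,s,J$ denote standard rationals, and $\ell,M,r$ denote standard integers.

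\subsection{Coarse dimension}
A \emph{parameter set} $C$ is a countable set containing a fixed set $C_0$. The latter consists of our data and a well-ordering of $X$, which is used to choose base points. We write $b\equiv_Cb'$ if $b$ and $b'$ satisfy the same formulas over $C$. Let
\[
\delta(b/C)=\inf\Big\{\operatorname{st}\frac{\log_p|S|}{N}: S\ni b\text{ hyperfinite and definable over }C\Big\}.
\]
We often omit $C$, writing $\delta(b)$ for $\delta(b/C)$ and $\delta(b/b')$ for $\delta(b/C,b')$. We say that $b'$ \emph{determines} $b$ if $\delta(b/b')=0$. The following properties are standard; see \cite{Hr} or \cite[\S2]{BB}.
\begin{itemize}
\item[(F1)] $\delta(b,b')=\delta(b')+\delta(b/b')$ when the terms are finite. Also, $\delta(b/C)$ decreases as $C$ grows, and it is the infimum of its values over finite subsets of $C$.
\item[(F2)] (Saturation.) A countable, finitely satisfiable set of formulas has a solution. The conditions $b\equiv_Cb'$ and $\delta(b/C,b')\ge\beta$ are countable conjunctions of formulas in $(b,b')$.
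\item[(F3)] Given $b$ and $C\subset C'$, there is $b'\equiv_Cb$ such that $\delta(\psi(b')/C')=\delta(\psi(b)/C)$ for every $C$-definable function $\psi$ for which the right side is finite. We call $b'$ a \emph{copy of $b$ over $C$ independent of $C'$}.
\end{itemize}
For a single $\psi$, (F3) is the usual existence of independent realizations. Finitely many $\psi$ are combined using (F1), and (F2) gives the general case.

\subsection{Cells and deficiency}
Let $\bG_0$ be the smallest normal $\Q_p$-subgroup of $\bG$ containing $H$, and let $\bG'$ be the product of the other simple factors. Put
\[
G_0=G\cap\bG_0(\Q_p),\qquad K'=K(l)\cap\bG'(\Q_p),\qquad\bar X=X/K'.
\]
Let $\fg=\Lie G_0$, $d=\dim\fg$ and $\fh=\Lie H$. Then $\fh$ generates $\fg$ as an ideal. The group $G_0$ acts on $\bar X$ with discrete stabilizers, and $K(1)\cap G_0$ has $p^{o(N)}$ orbits. Finite subgroups of $\SL_m(\Q_p)$ have bounded order. Hence compact subgroups of $G_0$ act with stabilizers of bounded order, which do not affect $\delta$.

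A matrix or vector is \emph{moderate} if its norm is at most $p^{rN}$ for some $r$. It is \emph{negligible} if its norm is at most $p^{-rN}$ for all $r$. Moderate scalars modulo negligible ones form a valued field $F\supset\Q_p$. For $j>0$ and $s\in\Q$ put
\[
K_j=K(jN)\cap G_0,\qquad a_s=a^{sN},\qquad U_s=u(p^{-2sN}\Z_p),\qquad U^-_s=u^-(p^{2sN}\Z_p).
\]
Let $P_0\subset K_H$ be the image of the upper triangular subgroup of $\SL_2(\Z_p)$, and let $P_s=a_{-s}P_0a_s$. Likewise $U_s=a_{-s}U_0a_s$ and $U_s^-=a_{-s}U^-_0a_s$.

Below, a \emph{group} is a compact subgroup of $G_0$ that consists of moderate elements and is definable over the current parameters. It is \emph{thick} if it contains some $K_j$. If $\Lambda\subset p^2\fg(\Z_p)$ is a lattice with $[\Lambda,\Lambda]\subset p^2\Lambda$, then $\exp\Lambda$ is a subgroup, and $\exp$ preserves indices of such lattices.

For thick $B\subset B'$ write $\ix{B':B}=\operatorname{st}(N^{-1}\log_p[B':B])$, and use the same notation for lattices. Let $\ix B=\operatorname{st}(-N^{-1}\log_p m_{G_0}(B))$ for a fixed Haar measure $m_{G_0}$. For $y\in\bar X$ we call the orbit $yB$ a \emph{cell}, and we define the \emph{deficiency}
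\[
D_y(B)=D_y(B/C)=\ix B-\delta(yB/C)\ge0 .
\]
It increases when $B$ shrinks or $C$ grows. If $h$ is moderate and definable, then $D_{yh}(B)=D_y(hBh^{-1})$. For $B\subset B'$ we have $D_y(B)-D_y(B')=\ix{B':B}-\delta(yB/yB')$. If $B_0=B_1B_2$ is a group, then $\delta(y(B_1\cap B_2)/yB_2)=\delta(yB_1/yB_2)\le\delta(yB_1/yB_0)$, so
\begin{equation}\label{sub}
D_y(B_1)-D_y(B_0)\le D_y(B_1\cap B_2)-D_y(B_2).
\end{equation}

For any group $V$ let
\[
\df_y(V)=\sup_B\big(D_y(B)-D_y(VB)\big),
\]
where $B$ runs over thick groups normalized by $V$. By \eqref{sub} the difference increases as $B$ shrinks, so any cofinal family of $B$ may be used. It follows that $\df_y(V)$ increases with $V$. Adding a parameter $b$ raises it by at most $\delta(b)$.

We say that $y$ is \emph{full along $V$} if $\df_y(V)=0$. This is a countable conjunction of formulas. We call $y$ \emph{$U$-full} if it is full along every $U_s$, and \emph{$P$-full} if it is full along every $P_s$.

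\begin{lemma}\label{compose}
Let $V_1,\dots,V_e\subset V$ be groups, and let $B$ be thick and normalized by $V$. There are $v_i\in V_i$ with
\[
\delta(v_1B,\dots,v_eB/y)\ge\sum_i\big(\ix{V_iB:B}-\df_y(V_i)\big),\qquad
\delta(yB/yVB)\ge\delta(v_1\cdots v_eB/y).
\]
\end{lemma}
\begin{proof}
Put $y_0=y$. Let $y_i$ be a copy of $y_{i-1}$ over $C\cup\{y_{i-1}V_iB\}$ independent of everything chosen so far. Choose $v_i\in V_i$ with $y_iB=y_{i-1}v_iB$. The data $y,v_1B,\dots,v_iB$ determine $y_iB$, so
\[
\delta(v_iB/y,v_1B,\dots,v_{i-1}B)\ge\delta(yB/yV_iB).
\]
Summing over $i$ gives the first inequality. Since $y_e\equiv_Cy$ and $y_eVB=yVB$, we also have $\delta(yB/yVB)\ge\delta(y_eB/y)=\delta(v_1\cdots v_eB/y)$.
\end{proof}

The next lemma is a form of the Mautner phenomenon.

\begin{lemma}\label{mautner}
Let $y$ be full along $K_H$ over $C$. Let $C'$ be obtained from $C$ by adding elements $b$ with $\delta(b/C)<\infty$. If $y$ is $U$-full over $C'$, then it is $P$-full over $C'$.
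\end{lemma}
\begin{proof}
By (F1) we may assume that only one element is added. Work over $C'$ and put $\epsilon(s)=\df_y(U_s^-)$, so that $\epsilon(0)<\infty$. For $J\ge2s>0$, inequality \eqref{sub} gives
\[
D_y(K_{2s})-D_y(U_0^-K_{2s})\le D_y(U_s^-K_J)-D_y(U_0^-K_J).
\]
The right side tends to $\epsilon(0)-\epsilon(s)$ as $J\to\infty$, and the left side tends to $\epsilon(0)$ as $s\to\infty$. Hence $\epsilon(s)\to0$.

The point $z=ya_{-s}$ is full along $U_0$ and has $\df_z(U_0^-)=\epsilon(s)$. Apply Lemma \ref{compose} to $U_0,U_0^-,U_0\subset K_H$ and $B=K_J$. We get a triple $(t,\sigma,t')$ whose residue modulo $p^{JN}$ has dimension at least $3J-\epsilon(s)$ over $z$. In particular $|\sigma|\ge p^{-(\epsilon(s)+o(1))N}$ when $J$ is large. The product $u(t)u^-(\sigma)u(t')$ comes from a matrix with entries $\sigma$, $1+t\sigma$ and $1+t'\sigma$. It therefore has dimension at least $3J-3\epsilon(s)$ modulo $K_J$.

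Thus $\df_y(a_{-s}K_Ha_s)=\df_z(K_H)\le3\epsilon(s)$. A given $P_{s'}$ lies in $a_{-s}K_Ha_s$ for all $s\ge s'$, so $\df_y(P_{s'})=0$.
\end{proof}

\section{Convexity of Entropy and an Extremal Point}\label{sec:convex}

The functions $j\mapsto D_y(K_j)$ and $j\mapsto D_y(K_HK_j)$ are uniformly Lipschitz, so they extend to real $j$. For $\ell\ge1$ put
\[
\Psi_\ell(y)=\Psi_\ell(y/C)=\frac1\ell\int_\ell^{2\ell}D_y(K_HK_j)\,dj\le2d\ell .
\]

\subsection{Monotonicity}
The following lemma is an averaged form of the convexity of translation-invariant submodular functions \cite{Mu}.

\begin{lemma}\label{concave}
For any $y$ and $0<s\le\ell/(10q)$,
\[
\frac1\ell\int_\ell^{2\ell}\big(D_{ya_s}(K_j)+D_{ya_{-s}}(K_j)-2D_y(K_j)\big)\,dj\le O(s^2/\ell).
\]
\end{lemma}
\begin{proof}
Let $Y_1,\dots,Y_d$ be a standard basis of $\fg$ consisting of weight vectors, with weights $\mu=(\mu_i)$. Then $\sum\mu_i=0$. For $\lambda\in\Q^d$ with $\max\lambda_i<2\min\lambda_i$, put
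\[
\phi(\lambda)=\delta\Big(y\exp\bigoplus_ip^{\lambda_iN}\Z_pY_i\Big).
\]
This function is $1$-Lipschitz in each variable and extends to real $\lambda$. By \eqref{sub} it is locally submodular. With $\mathbf 1=(1,\dots,1)$ we have $D_{ya_s}(K_j)=dj-\phi(j\mathbf 1+s\mu)$.

Mollifying preserves both properties, so we may assume that $\phi$ is smooth with $\partial_i\partial_{i'}\phi\le0$ for $i\ne i'$. For $\|\lambda\|_\infty\le\ell/10$ let $\Phi(\lambda)=\ell^{-1}\int_\ell^{2\ell}\phi(\lambda+j\mathbf 1)\,dj$. Its second derivatives satisfy $\Phi_{ii'}\le0$ for $i\neq i'$, and
\[
\sum_{i'}\Phi_{ii'}(\lambda)=\ell^{-1}\big(\partial_i\phi(\lambda+2\ell\mathbf 1)-\partial_i\phi(\lambda+\ell\mathbf 1)\big)=O(1/\ell).
\]
Therefore
\[
\sum_{i,i'}\mu_i\mu_{i'}\Phi_{ii'}=-\frac12\sum_{i,i'}(\mu_i-\mu_{i'})^2\Phi_{ii'}+\sum_i\mu_i^2\sum_{i'}\Phi_{ii'}\ge-O(1/\ell).
\]
Hence $\Phi(s\mu)+\Phi(-s\mu)-2\Phi(0)\ge-O(s^2/\ell)$, which is the claim.
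\end{proof}

\begin{prop}\label{monotone}
Let $y$ be $P$-full, let $0<s\le\ell/(10q)$, and put $H_s=K_H\cap K_s$. Then
\begin{equation}\label{gain}
\frac1\ell\int_\ell^{2\ell}\big(D_y(H_sK_j)-D_y(K_HK_j)\big)\,dj\le2\big(\Psi_\ell(ya_{-s})-\Psi_\ell(y)\big)+O(s^2/\ell).
\end{equation}
Moreover, $\Psi_\ell(ya_{-s})\ge\Psi_\ell(y)$ for all $s\ge0$.
\end{prop}
\begin{proof}
Put $z=ya_{-s}$, which is also $P$-full. Let $J=3\ell$ and $Q=zP_0K_J$. Take a copy $z'$ of $z$ over $C\cup\{Q\}$ independent of $z$. Write $z'\in zu(\tau)\varsigma K_J$, with $\tau\in\Z_p$ and $\varsigma\in P_0$ the image of a diagonal matrix. Since $\delta(z'K_J/z)=2J$, the residue of $\tau$ modulo $p^{JN}$ has dimension $J$ over $z$. In particular $|\tau|\ge p^{-o(N)}$. Define
\[
\hat y=z\,u^-(1/\tau).
\]
We compute three deficiencies for $j\in[\ell,2\ell]$. Translating by an unknown element of $H$ of norm $p^{o(N)}$ leaves only $p^{o(N)}$ possibilities for a $K_HK_j$-cell, so it does not change the dimension of that cell.

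\emph{The point $\hat y$.} Let $z_0$ be the base point of $Q$ and write $z\in z_0bK_J$ with $b\in P_0$. The pair $(b,\tau)$ has full dimension $3J$ over $Q$ at precision $p^{JN}$. Hence it has dimension $3j$ at precision $p^{jN}$. The stabilizer of $z_0$ has only $p^{o(N)}$ elements of the relevant size. So $Q$ and $\hat yK_j$ determine $bu^-(1/\tau)K_j$, and with it $(b,\tau)$ at precision $p^{jN}$. Thus $\delta(\hat yK_j/Q)\ge3j$. Each of $Q$ and $\hat yK_j$ determines $zK_HK_j$, so $\delta(\hat yK_j)\ge\delta(zK_HK_j)+3j$. That is,
\[
D_{\hat y}(K_j)\le D_z(K_HK_j).
\]

\emph{The point $\hat ya_s$.} We have $\hat ya_s=y\,u^-(p^{2sN}/\tau)\in yH_s$, so
\[
D_{\hat ya_s}(K_j)\ge D_y(H_sK_j).
\]

\emph{The point $\hat ya_{-s}$.} Let $w=\varphi\left(\begin{smallmatrix}0&-\tau\\1/\tau&0\end{smallmatrix}\right)$. Then $u^-(1/\tau)=u(\tau)wu(\tau)$, and therefore
\[
\hat ya_{-s}=zu(\tau)a_s\cdot w\,u(p^{2sN}\tau).
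\]
Up to an error in $K_{J-qs}$, this is the translate of $z'a_s$ by an element of $H$ of norm $p^{o(N)}$. As $z'a_s\equiv_Cy$, we get
\[
D_{\hat ya_{-s}}(K_j)\ge D_{\hat ya_{-s}}(K_HK_j)=D_y(K_HK_j).
\]

Lemma \ref{concave} applied to $\hat y$ now gives \eqref{gain}. The left side of \eqref{gain} is non-negative. For the last assertion, divide $s$ into $r$ equal steps, apply \eqref{gain} to each step, and let $r\to\infty$.
\end{proof}

\subsection{Admissible points}
Put $r_0=q(\dim\mathsf V+1)$. Call $y\in\bar X$ \emph{Diophantine} if
\begin{equation}\label{dio}
\|a_sg^{-1}v\|\le p^{rN}\ \Longrightarrow\ \|(a_sg^{-1}v)^1\|>p^{-r_0rN}
\end{equation}
for all $s\ge0$, $r\ge1$, $v\in\cV$ and all $g\in G$ above $y$. This is a countable conjunction of formulas, and it passes from $y$ to $ya_{-s}$ for $s\geq0$. Let $\theta_1=\min(1,\theta)$. A pair $(y,C)$ is \emph{admissible} if $y$ is Diophantine, $y$ is $P$-full over $C$, and
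\[
\Psi_\ell(y/C)\ge\theta_1\ell/(q+1)\qquad\text{for all }\ell\ge1 .
\]

\begin{lemma}\label{compact}
Let $y_i$ be Diophantine and $P$-full over $C_i$. After passing to a subsequence, there is a Diophantine $y$, $P$-full over some $C$, with $\Psi_\ell(y/C)\ge\lim_i\Psi_\ell(y_i/C_i)$ for all $\ell$.
\end{lemma}
\begin{proof}
We may assume that $\delta(y_iK_HK_j/C_i)\to\beta_j$ for every $j$. Consider the following conditions on $y$ and on sets $S_{j,r}$. The cell $yK_HK_j$ lies in $S_{j,r}$, and $\log_p|S_{j,r}|\le(\beta_j+1/r)N$. The point $y$ is Diophantine, and it is $P$-full over $C=C_0\cup\{S_{j,r}\}_{j,r}$. Any finitely many of these formulas are satisfied by $y_i$ and suitable $C_i$-definable sets, once $i$ is large. Now apply (F2).
\end{proof}

\begin{lemma}\label{exist}
An admissible pair exists.
\end{lemma}
\begin{proof}
Put $f_i(z)=\int_{\Z_p}f(zu(t)a^i)\,dt$, a function on $\bar X$, and let $E_i=\{f_i>\eta\}$. We have
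\[
\|f_i\|_2^2=\int_{\Z_p}\langle f(\cdot\,u(p^{-2i}t)),f\rangle\,dt\ll p^{\alpha l-\theta_1i},
\]
by \eqref{mix} and because $u(p^{-2i}t)\in K_Ha^{i'}K_H$ with $i'\ge i$ when $|t|\ge p^{-i}$.

The function $f_i$ has level $l+qi$. It is also invariant under a subgroup of index $p^{O(l)}$ in $K_H$. Indeed, if $h\in\SL_2(\Z_p)$ is congruent to $1$ modulo $p^{l+O(1)}$, then $\varphi(h)u(t)=u(t')\varphi(h')$. Here $t\mapsto t'$ is an isometry of $\Z_p$, the matrix $h'$ is lower triangular, and $a^{-i}\varphi(h')a^i\in K(l)$. Consequently $E_{sN}K_H$ has measure at most $p^{-\theta_1sN+o(N)}$, and it is a union of $K_HK_j$-cells whenever $j>qs$. So
\begin{equation}\label{deficient}
D_z(K_HK_j/C_0)\ge\theta_1s\qquad(z\in E_{sN}K_H,\ j>qs).
\end{equation}

The sequence $f_{n-i}(xu(t)a^i)$, $0\le i\le n$, is a martingale for the filtration by $t\bmod p^{2i}$. It is bounded by $1$, and by \eqref{bad} it starts at a value at least $2\eta$. By optional stopping, it stays above $\eta$ at all times for $t$ in a set $\mathcal T$ of measure at least $\eta=p^{-o(N)}$.

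By (F2), choose $t\in\mathcal T$ and a diagonal $\varsigma\in P_0$ such that $(t,\varsigma)$ lies in no $C_0$-definable set of measure at most $p^{-\epsilon N}$, for any standard $\epsilon>0$. Let $y_0\in\bar X$ be the image of $xu(t)a^n\varsigma$.

For Haar-random $(t,\varsigma)$, the law of this point is invariant under every $P_s$, because $n/N$ is infinite. If $y_0$ were not full along $P_s$, it would lie in a $C_0$-definable set that contains at most a proportion $p^{-\epsilon N}$ of the $B$-cells in each $P_sB$-cell, for some $B$ and $\epsilon$. This contradicts the choice of $(t,\varsigma)$. So $y_0$ is $P$-full.

We started from a counterexample to Proposition \ref{key}. Hence Lemma \ref{avoid} applies with $i_0=n-sN$, $R=p^{rN}$ and $\epsilon=p^{-r_0rN}$. It shows that \eqref{dio} fails only on a set of measure $\ll p^{-rN}$. So $y_0$ is Diophantine.

Finally, $y_0a_{-s}\in E_{sN}K_H$ for all $s>0$. Use \eqref{deficient} with $s=\ell/(q+1)$, followed by Proposition \ref{monotone}. This gives $\Psi_\ell(y_0a_{-s}/C_0)\ge\theta_1\ell/(q+1)$ for all $s\ge\ell/(q+1)$. Apply Lemma \ref{compact} to the points $y_0a_{-s}$ with $s\to\infty$.
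\end{proof}

\subsection{Extremal points}
By Lemmas \ref{compact} and \ref{exist}, the sum $\sum_\ell2^{-\ell}\Psi_\ell(y/C)$ attains its maximum on admissible pairs. We call the maximizers \emph{extremal}.

\begin{prop}\label{extremal}
Let $(y,C)$ be extremal.
\begin{enumerate}
\item The point $y$ is full along $K_H$.
\item Let $C'$ be obtained from $C$ by adding elements of finite dimension. If $y$ is $U$-full over $C'$, then $\delta(yK_j/C')=\delta(yK_j/C)$ for all $j$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By Proposition \ref{monotone}, the pair $(ya_{-s},C)$ is admissible and no $\Psi_\ell$ has decreased. By maximality, $\Psi_\ell(ya_{-s})=\Psi_\ell(y)$ for all $\ell$. The function $j\mapsto D_y(H_sK_j)-D_y(K_HK_j)$ is non-negative, and it is non-decreasing by \eqref{sub}. By \eqref{gain}, its average over $[\ell,2\ell]$ tends to $0$ as $\ell\to\infty$. So it vanishes. Taking $j=s$ gives $D_y(K_s)=D_y(K_HK_s)$ for all $s>0$.

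(2) By (1) and Lemma \ref{mautner}, $y$ is $P$-full over $C'$. Deficiencies do not decrease when parameters are added, so $(y,C')$ is admissible and hence extremal. By maximality and continuity, $D_y(K_HK_j/C')=D_y(K_HK_j/C)$ for all $j\ge1$. Apply (1) over both sets to replace $K_HK_j$ by $K_j$. The case $j<1$ follows from (F1).
\end{proof}

We record a consequence of (F1). Suppose that $y_1\equiv_Cy$ and that $\delta(y_1K_j/C')=\delta(yK_j/C)$ for all $j$, where $C'\supset C$. Then $D_{y_1}(B/C')=D_y(B/C)$ for every thick $C$-definable $B$. So $(y_1,C')$ is again extremal, and it inherits every fullness property of $(y,C)$. By (F3), we may therefore add any countable set of parameters at the cost of replacing $y$ by a copy.

\section{Bowen Balls and Additional Invariance}\label{sec:bowen}

\subsection{The algebra of full directions}
For an extremal pair $(y,C)$, let $W$ be the set of $C$-definable $Y\in p^N\fg(\Z_p)$ such that $y$ is full along $\exp(\Z_pY)$. Let $\fl\subset\fg(F)$ be the span of the reductions of the elements of $W$. From now on we fix an extremal pair for which $\dim\fl$ is maximal. Adding parameters as above does not change $\fl$. By Proposition \ref{extremal}(1) we have $\fh\subset\fl$.

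\begin{lemma}\label{normalize}
Let $g\in K_1$ satisfy $yg\equiv_Cy$, and suppose that $y$ is $U$-full over $C'=C\cup\{gK_j\}_j$. Then the reduction of $\log g$ normalizes $\fl$.
\end{lemma}
\begin{proof}
By Proposition \ref{extremal}(2), $\delta(yK_j/C')=\delta(yK_j/C)$ for all $j$. Let $y_1$ be a copy of $y$ over $C'$ independent of $g$. Then $(y_1,C\cup\{g\})$ is extremal, and it is full along $\exp(\Z_pY)$ for all $Y\in W$.

The cell $y_1gK_j$ is a $C'$-definable function of $y_1$, so $y_1gK_j\equiv_CygK_j\equiv_CyK_j$. Its dimension over $C\cup\{g\}$ equals that of $y_1K_j$, which is $\delta(yK_j/C)$. Hence $y_1g$ is also full along $\exp(\Z_pY)$ over $C\cup\{g\}$. Equivalently, $y_1$ is full along $\exp(\Z_p\Ad(g)Y)$.

Maximality of $\dim\fl$ gives $\Ad(g)\fl=\fl$. The series $\operatorname{ad}(\log g)=\log\Ad(g)$ converges over $F$, so it preserves $\fl$ as well.
\end{proof}

\begin{lemma}
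The space $\fl$ is a Lie subalgebra of $\fg(F)$.
\end{lemma}
\begin{proof}
Let $Y\in W$ be non-negligible and put $V=\exp(\Z_pY)$. A copy of $y$ over $C\cup\{yVK_J\}$ independent of $y$ has the form $yg$, with $g\in VK_J$ and $\delta(gK_j/y)=\ix{VK_j:K_j}$ for $j\le J$. By (F2) there is one $g$ with $yg\equiv_Cy$ that has these properties for all $J$.

Then $\delta(gK_j/y)=\delta(gK_j)$. By (F1), adding the cosets $gK_j$ to $C$ does not lower the dimension of any cell of $y$. So Lemma \ref{normalize} applies. The reduction of $\log g$ is a non-zero multiple of that of $Y$. Thus the reduction of $Y$ normalizes $\fl$.
\end{proof}

\subsection{Bowen balls}
Let $\fn$ be the normalizer of $\fl$ in $\fg(F)$. Since $[\fh,\fn]\subset\fl$, we can decompose into $\fh$-modules as
\[
\fg(F)=\fl\oplus\mathfrak z\oplus\fr,\qquad\fn=\fl\oplus\mathfrak z,\qquad[\fh,\mathfrak z]=0 .
\]
Split each summand into irreducible modules, lift their highest weight vectors to highest weight vectors of $\fg$, and add these to $C$. This gives a decomposition of $\fg$ into irreducible $H$-modules, together with a moderate weight basis whose dual basis is also moderate.

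In a summand of highest weight $\lambda$, let $Y_\mu$ be the standard weight basis, so that $\bigoplus\Z_pY_\mu$ is $K_H$-invariant. For integers $s\ge0$ take the lattice
\[
\bigoplus_\mu p^{(\lambda-\mu)sN}\Z_pY_\mu=p^{\lambda sN}\Ad(a_{-s})\bigoplus_\mu\Z_pY_\mu .
\]
Let $\Lambda_s$ be the sum of these lattices over all summands, and let $\Lambda_s^\fl,\Lambda_s^\fn,\Lambda_s^\fr$ be the corresponding partial sums. They are $U_s$-invariant, and $p^{qN}\Lambda_s\subset\Lambda_{s+1}\subset\Lambda_s$. From the definition,
\begin{equation}\label{slow}
(\Ad(u)-1)\Lambda_s\subset p^{2(s-s')N}\Lambda_0\qquad(u\in U_{s'},\ s'\le s).
\end{equation}
The tensor product of modules of highest weights $\lambda$ and $\lambda'$ has no weight above $\lambda+\lambda'$. Hence $[\Lambda_s,\Lambda_s]\subset p^{-r_1N}\Lambda_s$, with $r_1$ independent of $s$. Fix an integer $r_2>r_1$ with $p^{r_2N}\Lambda_0\subset p^N\fg(\Z_p)$, and replace every $\Lambda_s$ by $p^{r_2N}\Lambda_s$. As $\fn$ is a subalgebra, the \emph{Bowen balls}
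\[
B(s,M)=\exp\big(\Lambda_s^\fn\oplus p^{MN}\Lambda_s^\fr\big)\subset K_1\qquad(s,M\ge0)
\]
are thick groups normalized by $U_s$. Note that the torsion-free group $K_1$ acts freely on $\bar X$.

\begin{lemma}\label{Lfull}
Let $B_J=\exp(p^{JN}\Lambda_0)$ and $V_J=\exp(\Lambda_0^\fl+p^{JN}\Lambda_0)$. There is $\beta_1$ such that $\delta(yB_J/yV_J)\ge J\dim\fl-\beta_1$ for all $J>0$. Moreover $\fl\ne\fg(F)$.
\end{lemma}
\begin{proof}
Take $Y_1,\dots,Y_e\in W$ reducing to a basis of $\fl$, and multiply them by $p^{rN}$ with $r$ large. They then lie in $\Lambda_0^\fl$ up to negligible errors. By the Campbell--Hausdorff formula, the linear term of
\[
(t_1,\dots,t_e)\mapsto\log\big(\exp(t_1Y_1)\cdots\exp(t_eY_e)\big)
\]
dominates the higher terms on $\Z_p^e$. So this map shrinks distances by at most a factor $p^{O(N)}$. The induced product map modulo $B_J$ therefore has fibres of size $p^{O(N)}$, uniformly in $J$. Lemma \ref{compose} gives the inequality.

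If $\fl=\fg(F)$, the inequality shows that $D_y(K_j)$ is bounded in $j$. This contradicts admissibility.
\end{proof}

\subsection{Shearing}
\begin{prop}\label{shear}
For each $M$ we have $\delta(yB(s,M)/yB(s,0))=0$ for all large $s$.
\end{prop}
\begin{proof}
Suppose that the dimension is positive for arbitrarily large $s$, and take such an $s$. Put $B_0=B(s,0)$. Let $y'=yg$, with $g\in B_0$, be a copy of $y$ over $C\cup\{yB_0\}$ independent of $y$. Then $g\notin B(s,M)$.

Let $B=\exp(p^{JN}\Lambda_s)$ with $J>M+1$. It is normal in $B_0$ and normalized by $U_s$. Put $\xi=(yB,y'B)$, and let $O_{s'}$ be the orbit of $\xi$ under the diagonal action of $U_{s'}$. We claim that
\begin{equation}\label{joint}
\delta(\xi/O_{s'})=\ix{U_{s'}B:B}\qquad(s'\le s).
\end{equation}
It suffices to treat $s'=s$. Write $\iota=\ix{U_sB:B}$ and $\iota_0=\ix{U_sB_0:B_0}$. By independence, $\delta(\xi)=2\delta(yB)-\delta(yB_0)$. The two entries of $\xi$ lie in one $B_0$-cell. So the cells $yU_sB$ and $y'U_sB$ leave only $O([U_s\cap B_0:U_s\cap B])$ possibilities for $O_s$. These two cells also lie in a common $U_sB_0$-cell. As $y$ and $y'$ are full along $U_s$,
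\begin{align*}
\delta(O_s)&\le2\delta(yU_sB)-\delta(yU_sB_0)+(\iota-\iota_0)\\
&=2(\delta(yB)-\iota)-(\delta(yB_0)-\iota_0)+\iota-\iota_0=\delta(\xi)-\iota .
\end{align*}
This proves \eqref{joint}.

The pair $\xi$ determines its displacement $gB$. Moving $\xi$ by $u(t)$ replaces $\log g$ by $\Ad(u(-t))\log g$. We draw two conclusions.

(a) Some irreducible component of $\log g$ in $\fr$ lies outside $p^{MN}\Lambda_s$. Its highest weight coordinate, taken in a weight basis of $\Lambda_0$, is a polynomial along $U_s$ with supremum $\gg p^{-MN}$. By Remez, this coordinate is at most $p^{-(M+1)N}$ only on a proportion $\ll p^{-N/q}$ of $O_s$. That subset is definable from $O_s$, so by \eqref{joint} it does not contain $\xi$. Hence the $\fr$-component of $\log g$ is not in $p^{(M+1)N}\Lambda_0$.

(b) Suppose that $2(s-s')\ge j$ and $J\ge j$. By \eqref{slow}, the orbit $O_{s'}$ determines $gK_j$. It also determines $yU_{s'}B$, and together with $yB$ it determines $\xi$. So \eqref{joint} gives $\delta(yB/yU_{s'}B,gK_j)=\ix{U_{s'}B:B}$. Since $J$ is arbitrary, $y$ is full along $U_{s'}$ over $C\cup\{gK_j\}$.

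As $s$ can be taken arbitrarily large, (F2) provides one $g\in B(0,0)$ with $yg\equiv_Cy$ that satisfies the conclusion of (a), and that of (b) for all $s'$ and $j$. By Lemma \ref{normalize}, the reduction of $\log g$ lies in $\fn$. This contradicts (a).
\end{proof}

\begin{prop}\label{bounded}
The dimensions $\delta(yB(0,M))$ are bounded independently of $M$.
\end{prop}
\begin{proof}
Let $\omega=\ix{\Lambda_0^\fl:\Lambda_1^\fl}$, so that $\ix{\Lambda_0^\fl:\Lambda_s^\fl}=\omega s$. We have $p^{qN}\Lambda_s^\fr\subset\Lambda_{s+1}^\fr$, and the $\mathfrak z$-part of $\Lambda_s$ does not depend on $s$. Therefore
\[
\delta(yB(s+1,0)/yB(s,q))\le\ix{B(s,q):B(s,q)\cap B(s+1,0)}=\omega .
\]
Proposition \ref{shear} with $M=q$ now gives $\delta(yB(s,0))\le\omega s+\beta_0$ for some $\beta_0$ and all $s$. Given $M$, a second application shows that $\delta(yB(s,M))\le\omega s+\beta_0$ for some large $s$.

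Take $J$ so large that $B_J\subset B(s,M)$ and $V_J\subset B(0,M)$. By Lemma \ref{Lfull},
\begin{align*}
\delta(yB(s,M)/yB(0,M))&\ge\delta(yB(s,M)/yV_J)\\
&\ge\delta(yB_J/yV_J)-\ix{V_J\cap B(s,M):B_J}\\
&\ge(J\dim\fl-\beta_1)-(J\dim\fl-\omega s).
\end{align*}
Subtracting, we obtain $\delta(yB(0,M))\le\beta_0+\beta_1$.
\end{proof}

\section{Proof}

\subsection{Closing the orbit: proof of Proposition \ref{key}}\label{sec:closing}
Let $\beta$ be an integer bound in Proposition \ref{bounded}. Take $s>\beta+1$ and put $s'=s-(\beta+1)/2$. For $B=B(s,M)$, fullness along $U_s$ gives
\[
\delta\big(yU_{s'}B\,/\,yU_sB,\ yB(0,M)\big)\ge2(s-s')-\beta>0 .
\]
So some point of $yU_sB\cap yB(0,M)$ lies outside $yU_{s'}B$. Since $B\subset B(0,M)$, there is $t$ with $p^{2s'N}<|t|\le p^{2sN}$ and $yu(t)\in yB(0,M)$. By (F2), one $t$ works for all $M$.

Let $g$ lie in a fixed standard compact fundamental set for $\Gamma_0$ and represent the image of $y$ in $\Gamma_0\backslash G/K'$. We have shown that for each large $s$ there is such a $t$ with
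\begin{equation}\label{return}
gu(t)=\gamma g\nu\kappa',\qquad\gamma\in\Gamma_0,\quad\kappa'\in K',\quad\nu\in\bigcap_MB(0,M).
\end{equation}
The elements $u(t)$, $\nu$ and $\kappa'$ all preserve $\fl$. Hence $\gamma$ belongs to the external group
\[
\Sigma=\{\gamma\in\Gamma_0\text{ moderate}:\ \rho(\gamma)\text{ preserves }\Ad(g)\fl\subset\Mat_m(F)\}.
\]
Choose a basis $\rho(\gamma_1),\dots,\rho(\gamma_e)$, with $\gamma_i\in\Sigma$, for the span of $\rho(\Sigma)$ over the nonstandard rationals. Put $v=\rho(\gamma_1)\wedge\dots\wedge\rho(\gamma_e)$. This vector is moderate. It satisfies $\|v\|\gg1$, because it is non-zero, has coordinates in $\Z[1/p]$ and is bounded over $\R$. Each $\gamma\in\Sigma$ multiplies $v$ by a rational number. That number is $\pm1$, since $\bG(\R)$ is compact.

Suppose that $v$ is fixed by $\bG$. The $\Q_p$-span of the $\rho(\gamma_i)$ contains $1$ and is stable under $\rho(G)$, so it contains $\rho(h)$ for every standard $h\in G_0$. By Cramer's rule the coefficients are moderate. Thus $\rho(h)$ preserves $\Ad(g)\fl$. These $h$ are Zariski dense in $\bG_0$, so $\fl$ is an ideal. It contains $\fh$, so $\fl=\fg(F)$, contrary to Lemma \ref{Lfull}. Therefore $v\in\cV$.

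Put $w=g^{-1}v$. By \eqref{return}, $\|u(-t)w\|=\|w\|$ for moderate $t$ whose reductions in $F$ are arbitrarily large. A non-constant polynomial over $F$ tends to infinity with $|t|$. So the reduction of $w$ is $U$-fixed, and $w$ is a sum of highest weight vectors up to a negligible error. It follows that
\[
\|a_sw\|\ll\|w\|,\qquad\|(a_sw)^1\|\ll p^{-sN}\|w\|\qquad(s\ge0).
\]
For large $s$ this violates \eqref{dio}. The contradiction proves Proposition \ref{key}.\qed

\subsection{From vectors to orbits}
We return to the standard setting. Let $v\in\cV$, $g\in G$ and $w=g^{-1}v$, with $\|w\|\le R$. The stabilizer $L_w$ of $w$ in $G$ is proper. We claim that
\begin{equation}\label{orbit}
\vol(\Gamma gL_w)\ll p^lR^{\dim\mathsf V},\qquad\operatorname{dist}(Y,\Lie L_w)\ll R^{\dim G}\|Yw\|\quad(Y\in\Lie G).
\end{equation}
Cover $X$ by $O(p^l)$ sets $\Gamma g_iK(1)$. If $\Gamma g_ih\in\Gamma gL_w$ with $h\in K(1)$, then $v'=g_ihw$ lies in $\cV$ and $\|g_i^{-1}v'\|\le R$. The pair $(i,v')$ determines $h$ modulo $L_w\cap K(1)$. So the first bound follows from \eqref{count}.

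For the second bound we may assume that $g$ lies in a fixed compact set. In a suitable rational basis, the map $Y\mapsto Yv$ has entries in $\Z[1/p]$ that are bounded over $\R$ and $\ll R$ over $\Q_p$. Its non-zero minors therefore have $p$-adic norm $\gg1$, and Cramer's rule applies.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that (1) fails for $x=\Gamma g$. If $T=p^{2n}$, we use $xu(p^{-2n}t)=xa^{-n}u(t)a^n$ and apply Proposition \ref{key} to $ga^{-n}$. We get $v\in\cV$ such that $w_t=u(-t)g^{-1}v$ has norm $\ll p^{A_1l}$ for $|t|\le T$. If $T=p^{2n+1}$, then (1) fails on a ball of radius $p^{2n}$. The resulting bound extends to $|t|\le T$ up to a constant, because $w_t$ is a polynomial of bounded degree.

Differentiating gives $\|\mathsf e\,w_t\|\ll p^{A_1l}/T$. Now (2) follows from \eqref{orbit} with $L=L_{w_0}$, provided that $A$ is large enough.
\end{proof}

\begin{lemma}\label{stable}
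Let $\fm\subset\Lie G$ be a subalgebra, and suppose that a fixed basis of $\fh$ lies within a sufficiently small $\epsilon$ of $\fm$. Then $\Ad(g_1)\fh\subset\fm$ for some $g_1\in G$ with $\|g_1-1\|\ll\epsilon$. The constants do not depend on $\fm$.
\end{lemma}
\begin{proof}
It suffices to show that conjugation by an element within $O(\epsilon)$ of $1$ halves the distance $\epsilon$, since we may then iterate. Suppose not. Then there are counterexamples $\fm_i\to\fm_\infty\supset\fh$, at distances $|\epsilon_i|\to0$ with $\epsilon_i\in\Q_p$.

For $Y\in\fh$ write $Y\in\fm_i+\epsilon_ib_i(Y)$, with $b_i(Y)$ in a fixed complement of $\fm_\infty$. We may assume that $b_i\to b$. As the $\fm_i$ are subalgebras, $b$ is a $1$-cocycle with values in $\Lie G/\fm_\infty$. By Whitehead's lemma, $b(Y)\equiv[Y,Z]$ for some $Z$. Then $\Ad(\exp\epsilon_iZ)Y$ is within $o(|\epsilon_i|)$ of $\fm_i$, a contradiction.
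\end{proof}

\begin{proof}[Proof of Theorem \ref{translates}]
Suppose that (1) fails. Let $v$ be given by Proposition \ref{key} and put $w=g^{-1}v$. The highest weight coordinates of $u(-t)w^1$ are expanded by at least $p^n$ under $a^{-n}$. Hence
\begin{equation}\label{close}
\|w\|\ll p^{A_1l},\qquad\|w^1\|\ll p^{A_1l-n}.
\end{equation}
By \eqref{orbit}, a fixed basis of $\fh$ lies within $p^{O(l)-n}$ of $\Lie L_w$. Lemma \ref{stable} gives $g_1$ with $\|g_1-1\|\le p^{O(l)-n}$ such that $H$ fixes $g_1^{-1}w$. Let $L$ be the stabilizer of this vector. Its orbit $xg_1L$ has the required volume by \eqref{orbit}.
\end{proof}

\subsection{The corollaries}
\begin{proof}[Proof of Corollary \ref{algebraic}]
For $v\in\cV$ we have $(g^{-1}v)^1\ne0$. Otherwise \eqref{orbit} would give a compact orbit $xL$ with $L\supset H$ proper. The linear map $v\mapsto(g^{-1}v)^1$ has algebraic coefficients, and $v$ has height $\ll\|v\|$. Liouville's inequality gives $\|(g^{-1}v)^1\|\gg\|v\|^{-O(1)}$, with constants depending on $g$.

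Thus \eqref{close} is impossible at level $\lfloor\kappa n\rfloor$, for small $\kappa$ and large $n$. This proves the bound for $l\le\kappa n$ and large $n$. It is trivial in the remaining cases.
\end{proof}

\begin{proof}[Proof of Corollary \ref{entropy}]
We follow the telescoping argument of \cite{Ru}. Assume that $m_X(f)=0$ and put $\Delta=2\log p-h_\mu(a,U)$. Let $F_n$ be the average of $f$ over $u(p^{-2n}\Z_p)$.

For $n'<n$, an atom of $\mathcal A_n$ consists of $p^{2(n-n')}$ atoms of $\mathcal A_{n'}$. By $a$-invariance and the chain rule, the conditional distribution of these atoms has mean relative entropy $(n-n')\Delta$ with respect to the uniform distribution. Pinsker's inequality and the Cauchy--Schwarz inequality give
\[
|\mu(F_{n'})-\mu(F_n)|\le\|F_{n'}\|_\infty\sqrt{2(n-n')\Delta}.
\]
We have $F_{n'}=f$ for $n'=-l-O(1)$. Theorem \ref{translates}, applied at the points $xa^{-n}$, gives $\|F_n\|_\infty\le p^{-\lfloor n/A\rfloor}\|f\|_\infty$ for all $n\ge n_0$, where $n_0\ll_Xl$. Use the displayed inequality once to pass from $f$ to $F_{n_0}$, and then sum it over the steps from $n$ to $n+1$ for $n\ge n_0$.
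\end{proof}

\end{document}
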